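# The classification of smooth noncommutative tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all smooth noncommutative tori, in every dimension, with no Diophantine or simplicity hypothesis. Two of them are Morita equivalent exactly when their matrices lie in one $SO(n,n|\mathbb Z)$-orbit, which answers a question of Rieffel and Schwarz. They are isomorphic exactly when their commutation bicharacters are isomorphic. We also prove a structure theorem for all isomorphisms. For every simple torus we determine the Picard group modulo approximately inner automorphisms, and the weak homotopy type of the diffeomorphism group.

## 1. Introduction

Let $n\ge2$, let $\mathcal T_n$ be the space of real skew-symmetric $n\times n$ matrices, and write $e(s)=e^{2\pi is}$. For $\theta\in\mathcal T_n$, the smooth noncommutative torus $\mathcal A_\theta$ consists of the series $\sum_{x\in\mathbb Z^n}a_xU_x$ with rapidly decreasing coefficients, where
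$$U_xU_y=e(x\cdot\theta y/2)\,U_{x+y},\qquad U_x^*=U_{-x}.$$
Put $U_l=U_{e_l}$. We write $V_y,V_l$ for the corresponding elements of $\mathcal A_{\theta'}$. The matrix $\theta$ is *nondegenerate* if no nonzero $x\in\mathbb Z^n$ has $\theta x\in\mathbb Z^n$. This is equivalent to simplicity of the C\*-completion. All homomorphisms and Morita equivalences are over $\mathbb C$.

The group $SO(n,n|\mathbb Z)$ consists of the integer matrices of determinant $1$ preserving the quadratic form $(m,x)\mapsto m\cdot x$ on $\mathbb R^n\oplus\mathbb R^n$. In block form it acts by
$$g\theta=(g_{11}\theta+g_{12})(g_{21}\theta+g_{22})^{-1},$$
whenever the inverse exists.

### Previous results

Rieffel and Schwarz [RS] proved that $\mathcal A_{g\theta}$ and $\mathcal A_\theta$ are Morita equivalent for generic $\theta$. Li [Li] proved this whenever $g\theta$ is defined. Rieffel and Schwarz asked whether the converse holds for the smooth algebras, and showed that it fails for the C\*-algebras.

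Schwarz [S] proved the converse for *complete* Morita equivalences, which by definition carry a compatible connection of constant curvature. The best result for ordinary Morita equivalence is due to Elliott and Li [EL]. They proved the converse on a set $\mathcal T_n'$ of full measure, defined by a Diophantine condition which says that all approximately inner derivations are inner.

For isomorphism, Cuntz, Elliott, Goodman and Jorgensen [CEGJ] classified the tori with nondegenerate $\theta\in\mathcal T_n'$. Further partial results are in [DEKR, BCEN]. For $n=2$ both classifications are classical [R1].

For $n=2$ and Diophantine angle, Elliott [E] showed that every \*-automorphism is the product of an inner one and one that sends monomials to monomials. Kodaka [K] showed that this can fail for Liouville angles.

The set $\mathcal T'_n$ is meagre. Indeed, a Baire-generic $\theta$ is nondegenerate and admits distinct nonzero $x_k\in\mathbb Z^n$ with $\operatorname{dist}(\theta x_k,\mathbb Z^n)<(1+|x_k|)^{-k}$. Then $\sum_k\operatorname{ad}U_{x_k}$ is approximately inner but not inner.

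### New results

**Theorem A.** *Let $\theta\in\mathcal T_n$ and $\theta'\in\mathcal T_{n'}$ be arbitrary.*

1. *$\mathcal A_\theta$ and $\mathcal A_{\theta'}$ are Morita equivalent if and only if $n=n'$ and $\theta'=g\theta$ for some $g\in SO(n,n|\mathbb Z)$.*
2. *They are isomorphic if and only if $n=n'$ and $\theta'-R^{\mathsf T}\theta R\in M_n(\mathbb Z)$ for some $R\in GL_n(\mathbb Z)$.*

For $R$ as in (2) and $|c_l|=1$, the assignment $V_l\mapsto c_lU_{Re_l}$ defines a \*-isomorphism, which we call *monomial*. A *shear* is an automorphism of the form $V_y\mapsto e(v\cdot y)V_y$, where $v_1,\dots,v_n$ are self-adjoint and central. On a commutative torus, the shears are the diffeomorphisms homotopic to the identity.

**Theorem B.** *For every algebra isomorphism $\phi:\mathcal A_{\theta'}\to\mathcal A_\theta$ there are a shear $\psi$, a monomial isomorphism $\mu$ and invertible elements $u_k\in\mathcal A_\theta$ such that, in the smooth topology,*
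$$\phi\psi(b)=\lim_{k\to\infty}u_k\,\mu(b)\,u_k^{-1}\qquad(b=V_1,\dots,V_n).$$
*If $\phi$ preserves the involution, the $u_k$ can be taken unitary and the formula holds for all $b$. If $\theta$ is nondegenerate, one can take $\psi=\mathrm{id}$.*

Now let $\theta$ be nondegenerate. We use the following groups.

- $\operatorname{Pic}(\mathcal A_\theta)$ is the group of isomorphism classes of invertible bimodules.
- $\operatorname{Diff}(\mathcal A_\theta)$ is the group of \*-automorphisms $\phi$, with the topology of pointwise convergence of $\phi$ and $\phi^{-1}$.
- $G_\theta\subset\operatorname{Diff}(\mathcal A_\theta)$ consists of the pointwise limits of inner \*-automorphisms.
- $H_\theta=\big((\mathcal U/\mathbb T)\rtimes\mathbb T^n\big)\big/\{([U_x],\theta x):x\in\mathbb Z^n\}$, with the quotient topology. Here $\mathcal U$ is the unitary group of $\mathcal A_\theta$, and $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ acts by $\alpha_t(U_x)=e(t\cdot x)U_x$.

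**Theorem C.** *Let $\theta$ be nondegenerate.*

1. *There is a homomorphism of $\operatorname{Pic}(\mathcal A_\theta)$ onto $\{g\in SO(n,n|\mathbb Z):g\theta=\theta\}$. Its kernel consists of the classes of automorphisms that are limits, on the generators, of inner automorphisms.*
2. *$G_\theta$ is an open normal subgroup of $\operatorname{Diff}(\mathcal A_\theta)$, with quotient*
$$GL_n(\mathbb Z)_\theta=\{R\in GL_n(\mathbb Z):R^{\mathsf T}\theta R-\theta\in M_n(\mathbb Z)\}.$$
3. *The map $H_\theta\to G_\theta$, $(u,t)\mapsto\operatorname{Ad}u\circ\alpha_t$, is a weak homotopy equivalence.*

Thus Elliott's description of the diffeomorphism group, although false in general, holds up to weak homotopy for every simple torus.

### The method

As in [EL], we look for a connection of constant curvature on an equivalence bimodule. Without a Diophantine condition, the derivations induced by a connection can only be made *close* to the standard ones. Small divisors may make the curvature $F$ enormous in the process. However, the derivation $\operatorname{ad}F$ becomes small.

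We therefore solve the constant curvature equation in the norms $\|\operatorname{ad}b\|_s+\eta\|b\|_s$ with $\eta$ very small. The key point is Lemma 2.2: in these norms the commutator loses only one derivative, with constants independent of $\eta$ and of the matrix. The Coulomb gauge regains that derivative.

The gauge fixing is modelled on the classical arguments of Kuranishi and Uhlenbeck. The treatment of flat connections in §6 follows an idea of Connes and Rieffel [CR].

### Conventions and quoted facts

Put $|x|=\sum|x_j|$, $\langle x\rangle=1+|x|$ and $\|a\|_s=\sum\langle x\rangle^s|a_x|$. These norms are submultiplicative and define the topology of $\mathcal A_\theta$. Bounded sets are precompact. Let $\delta_jU_x=x_jU_x$ and $\tau(a)=a_0$. The topology is also defined by the seminorms $\|\delta^\gamma a\|$, where $\|\cdot\|$ is the C\*-norm. We write $\mathcal A=\mathcal A_\theta$ and $\mathcal B=\mathcal A_{\theta'}$, and use $\delta'_l,\tau',\alpha'$ for $\mathcal B$.

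Besides elementary Morita theory we use two facts.

- **(F1)** For a projection $p\in M_N(\mathcal A)$, the algebra $pM_N(\mathcal A)p$ is closed under holomorphic functional calculus in its C\*-completion. Algebra isomorphisms between algebras of this kind are homeomorphisms [EL, Theorem 2.3 and Example 2.6].
- **(F2)** $\mathcal A_{g\theta}$ and $\mathcal A_\theta$ are Morita equivalent whenever $g\theta$ is defined [Li, Theorem 1.1].

The "if" parts of Theorem A follow from (F2) and the monomial isomorphisms. For surjectivity in Theorem C(1) we also use the explicit form of Li's bimodules.

## 2. Derivations and the key estimate

By a derivation we mean a continuous derivation. Put
$$\chi_z(y)=e(y\cdot\theta'z),\qquad \kappa(z)=\max_l|1-\chi_z(e_l)|,\qquad\Gamma=\{z:\kappa(z)=0\}.$$
Then $V_yV_z=\chi_z(y)V_zV_y$. The centre $Z$ of $\mathcal B$ consists of the series supported on $\Gamma$. Let $\mathbb E:\mathcal B\to Z$ discard the other coefficients. It is a $Z$-linear trace.

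For a derivation $D$ of $\mathcal B$ write
$$D(V_y)=\sum_zd(z,y)V_zV_y,\qquad |D|_z=\max_l|d(z,e_l)|,\qquad\|D\|_s=\sum_z\langle z\rangle^s|D|_z .$$
The Leibniz rule says that $d(z,y+y')=d(z,y)+\chi_z(y)d(z,y')$. Consequently
$$|d(z,y)|\le|y|\,|D|_z,\qquad d(z,y)\big(1-\chi_z(y')\big)=d(z,y')\big(1-\chi_z(y)\big).\tag{1}$$
In particular
$$\|Db\|_s\le\|D\|_s\|b\|_{s+1}.\tag{2}$$
So convergence of derivations in all the norms $\|\cdot\|_s$ is the same as pointwise convergence, and the Lie bracket is continuous.

Let $\mathcal I=\mathcal I(\mathcal B)$ be the closure of the inner derivations. It is a Lie ideal and a $Z$-module, and it is invariant under automorphisms. Each $r\in\mathcal I$ vanishes on $Z$ and satisfies $\tau'\circ r=0$. The following decomposition goes back to Bratteli, Elliott and Jorgensen [BEJ].

**Lemma 2.1.** *Every derivation is uniquely $D=\sum_la_l\delta'_l+r$ with $a_l\in Z$ and $r\in\mathcal I$. Here $a_l=\mathbb E(D(V_l)V_l^{-1})$. For real $\nu\ge1$ there are $h^\nu\in\mathcal B$, depending continuously on $(r,\nu)$, with*
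$$\|r-\operatorname{ad}h^\nu\|_s\le\nu^{-1}\|r\|_{s+1}.$$
*If $r(b^*)=-r(b)^*$ for all $b$, then $h^\nu$ is self-adjoint.*

*Proof.* For $z\in\Gamma$ the function $d(z,\cdot)$ is additive, and these modes give $\sum a_l\delta'_l$. They vanish for inner derivations, hence on $\mathcal I$. This proves uniqueness.

For $z\notin\Gamma$, (1) gives $d(z,y)=h_z(1-\chi_z(y))$ for a unique scalar $h_z$. This mode is $\operatorname{ad}(h_zV_z)$. Take
$$h^\nu=\sum_{z\notin\Gamma}\max(0,1-|z|/\nu)\,h_zV_z .$$
The estimate is immediate. The last hypothesis gives $h_{-z}=\overline{h_z}$. ∎

For $\eta>0$ define
$$N_s(b)=\|\operatorname{ad}b\|_s+\eta\|b\|_s=\sum_y\langle y\rangle^s\big(\kappa(y)+\eta\big)|b_y| .$$
For fixed $\eta$, this norm is equivalent to $\|\cdot\|_s$.

**Lemma 2.2 (key estimate).** *For every $\eta>0$, integer $s\ge0$, derivation $D$ and $b\in\mathcal B$,*
$$N_s(Db)\le\|D\|_{s+1}N_0(b)+\|D\|_0N_{s+1}(b)+2^{s+1}\|D\|_sN_s(b).\tag{3}$$
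*In particular,*
$$N_s([b,b'])\le N_{s+1}(b)N_0(b')+N_0(b)N_{s+1}(b')+2^{s+1}N_s(b)N_s(b').\tag{4}$$

*Proof.* By skew-symmetry, $|1-\chi_z(y)|=|1-\chi_y(z)|\le|z|\kappa(y)$. Take $y'=e_l$ in (1) and maximize over $l$ to get
$$|d(z,y)|\,\kappa(z)\le|z|\,|D|_z\,\kappa(y).$$
Since $\kappa(z+y)\le\kappa(z)+\kappa(y)$, this and the first part of (1) give
$$|d(z,y)|\big(\kappa(z+y)+\eta\big)\le(|z|+|y|)\,|D|_z\big(\kappa(y)+\eta\big).$$
Therefore
$$N_s(Db)\le\sum_{z,y}(\langle z\rangle+\langle y\rangle)^{s+1}|D|_z\big(\kappa(y)+\eta\big)|b_y|.$$
Now (3) follows from $(u+v)^{s+1}\le u^{s+1}+v^{s+1}+2^{s+1}u^sv^s$, valid for $u,v\ge1$. For (4), take $D=\operatorname{ad}b$ and use $\|\operatorname{ad}b\|_s\le N_s(b)$. ∎

## 3. The linear part of a Morita equivalence

Let $E$ be an invertible $\mathcal B$–$\mathcal A$-bimodule. Write $E=p\mathcal A^N$ with $p$ a full projection. The left action identifies $\mathcal B$ with $\operatorname{End}_{\mathcal A}(E)=pM_N(\mathcal A)p$, and by (F1) it does so homeomorphically. The matrix involution, written $\dagger$, may differ from the involution of $\mathcal B$.

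The map $z\mapsto zp$ identifies the centre of $\mathcal A$ with $Z$. The algebra $Z$ is $C^\infty(M)$ for a torus $M$, possibly a point, on which $\alpha'$ acts transitively by translations. The two involutions agree on $Z$, since for either one the self-adjoint elements of $Z$ are those with real spectrum.

A *connection* is a tuple of linear maps $\nabla_j:E\to E$ with
$$\nabla_j(\xi a)=(\nabla_j\xi)a+\xi\,\delta_ja.$$
The connections are exactly the tuples $p\delta_j+b_j$ with $b_j\in\mathcal B$. A connection *induces* the derivations $D_j=[\nabla_j,\cdot\,]$ of $\mathcal B$. Its *curvature* $F_{jk}=[\nabla_j,\nabla_k]\in\mathcal B$ satisfies
$$\operatorname{ad}F_{jk}=[D_j,D_k],\qquad D_iF_{jk}+D_jF_{ki}+D_kF_{ij}=0.\tag{5}$$
The curvature of $\nabla+b$ is
$$F_{jk}+D_jb_k-D_kb_j+[b_j,b_k].\tag{6}$$

**Proposition 3.1.** *We have $n=n'$. After composing the left action with a shear $\psi$, the connection $p\delta_j$ induces derivations*
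$$D_j=\partial_j+r_j,\qquad\partial_j=\sum_lP_{jl}\delta'_l,\qquad P\in GL_n(\mathbb R),\quad r_j\in\mathcal I.$$
*If $\theta$ is nondegenerate, no shear is needed.*

*Proof.* Start with $D_j(b)=p\,\delta_j(b)\,p$. By Lemma 2.1, $D_j\in X_j+\mathcal I$, where $X_j=\sum_la_{jl}\delta'_l$ and $a_{jl}\in Z$. On $Z$ we have $X_j=D_j=\delta_j$.

*Step 1: $(a_{jl})$ is invertible.* For a derivation $\delta$ of $\mathcal A$ put $\hat\delta(b)=p\,\delta(b)\,p$. The map $\delta\mapsto\hat\delta$ is $Z$-linear and sends $\mathcal I(\mathcal A)$ into $\mathcal I(\mathcal B)$. We check that it is onto modulo inner derivations.

Choose columns $\xi_i\in E$ and rows $\zeta_i=\zeta_ip$ with $\sum\zeta_i\xi_i=1$. Given a derivation $D$ of $\mathcal B$, put $T\xi=\sum_iD(\xi\zeta_i)\xi_i$. Then $[T,b]=D(b)$. For $a\in\mathcal A$, the map $\xi\mapsto T(\xi a)-(T\xi)a$ is $\mathcal B$-linear. It is therefore right multiplication by
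$$\delta(a):=\sum_i\zeta_i\big(T(\xi_ia)-(T\xi_i)a\big).$$
This $\delta$ is a continuous derivation, and $T-p\delta$ is $\mathcal A$-linear. So $D-\hat\delta$ is inner.

By Lemma 2.1 for both algebras, the $n$ rows of $(a_{jl})$ generate $Z^{n'}$. Hence $n\ge n'$. By symmetry $n=n'$, and so $(a_{jl})\in GL_n(Z)$.

*Step 2: the $a_{jl}$ are self-adjoint.* Let $\operatorname{Tr}:\mathcal B\to Z$ be the matrix trace followed by the centre-valued trace of $\mathcal A$. Since $p\,\delta_j(p)\,p=0$, we have $\operatorname{Tr}\circ D_j=\delta_j\circ\operatorname{Tr}$. Thus $\operatorname{Tr}p$ is a scalar, and it is positive. By conjugation invariance, $\operatorname{Tr}$ kills $V_y$ for $y\notin\Gamma$. Hence $\mathbb E=\operatorname{Tr}/\operatorname{Tr}p$. In particular $\mathbb E$ preserves $\dagger$, and $\mathbb ED_j=\delta_j\mathbb E$.

The map $\omega_j(w)=\mathbb E(D_j(w)w^{-1})$ is a homomorphism $\mathcal B^\times\to Z$. Its values on $\dagger$-unitaries are self-adjoint, because $D_j(b^\dagger)=-D_j(b)^\dagger$. By Duhamel's formula, $\omega_j(e^h)=\delta_j\mathbb E(h)$.

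By (F1), there is a polar decomposition $V_l^m=u_me^{h_m}$ in $\mathcal B$ with respect to $\dagger$. By continuity of the identification, the matrix C\*-norms of $V_l^{\pm m}$ grow polynomially. So the matrix C\*-norm of $h_m$ is $O(\log m)$. Now
$$a_{jl}=\omega_j(V_l)=\tfrac1m\,\omega_j(u_m)+\tfrac1m\,\delta_j\mathbb E(h_m).$$
The first term is self-adjoint. Each Fourier coefficient in $\mathcal A$ of the second term tends to $0$. So $a_{jl}$ is self-adjoint.

If $\theta$ is nondegenerate, then $Z=\mathbb C$ and the proof is complete.

*Step 3: making the coefficients constant.* By (5), $[X_j,X_k]\in\mathcal I$. Uniqueness in Lemma 2.1 gives $\delta_ja_{kl}=\delta_ka_{jl}$. Fourier expansion in the centre of $\mathcal A$ then gives
$$a_{jl}=P_{jl}-2\pi i\,\delta_jv_l,\qquad P_{jl}\in\mathbb R,\quad v_l=v_l^*\in Z.$$
The $v_l$ are smooth real functions, so each norm $\|e(v\cdot y)\|_s$ grows polynomially in $y$. Thus $\psi(V_y)=e(v\cdot y)V_y$ defines a continuous \*-endomorphism of $\mathcal B$. Evaluating on $V_y$ shows that
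$$X_j\psi=\psi\partial_j .$$

We show that $\psi$ is invertible. On $Z$ it is composition with the smooth map $\sigma:M\to M$, $\sigma(\chi)=\chi\circ\alpha'_{v(\chi)}$. This map is homotopic to the identity, hence surjective.

By Steps 1 and 2, the real vector fields $2\pi iX_j$ span every tangent space of $M$. The derivative of $\sigma$ sends them to the constant vector fields $2\pi i\partial_j$. So $\sigma$ has constant rank, and by Sard's theorem this rank is maximal. Thus $\sigma$ is a covering homotopic to the identity, hence a diffeomorphism.

Put $v'=(\psi|_Z)^{-1}v$. Then $V_y\mapsto e(-v'\cdot y)V_y$ is inverse to $\psi$, so $\psi$ is a shear. For the new left action, the induced derivations are $\psi^{-1}D_j\psi\in\partial_j+\mathcal I$. Step 1, applied to the new bimodule, shows that $P$ is invertible. ∎

## 4. Connections of constant curvature

From now on $E$ is normalized as in Proposition 3.1. Let $\nabla_j=p\delta_j$, with curvature $F$, and put
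$$\Phi_{jk}=2\pi i\,\tau'(F_{jk}).$$
Since $\tau'\circ D_j=0$, formula (6) shows that every connection gives the same skew-symmetric matrix $\Phi$.

We need a fixed point lemma in which one smallness condition controls all derivatives.

**Lemma 4.1.** *For each $\nu\ge1$, fix $\eta_\nu>0$ and equip a fixed finite power of $\mathcal B$ with the corresponding norms $N_s$, taking the maximum over components. Let $\Theta_\nu(b)=f+Lb+Q(b,b)$, where $f$, the linear map $L$ and the bilinear map $Q$ may depend on $\nu$. Suppose that for all integers $s\ge0$,*
$$N_{s+1}(f)\le\varepsilon_s,\qquad N_{s+1}(Lb)\le\varepsilon_0N_{s+1}(b)+\varepsilon_sN_s(b),$$
$$N_{s+1}(Q(b,b'))\le C\big(N_{s+1}(b)N_0(b')+N_0(b)N_{s+1}(b')\big)+C_sN_s(b)N_s(b').$$
*Assume that $C$ and $C_s$ are independent of $\nu$, and that $\varepsilon_s=\varepsilon_s(\nu)\to0$ for each $s$. Then, for all large $\nu$, the iterates $\Theta_\nu^k(0)$ converge in every norm to a fixed point $b^\nu$. Moreover $N_s(b^\nu)\to0$ for each $s$.*

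*Proof.* Take $\nu$ so large that $2\varepsilon_0+4\varepsilon_0(2C+C_0)\le\frac12$. The case $s=0$ shows that $\Theta_\nu$ preserves the ball $N_1\le2\varepsilon_0$ and is a $\frac12$-contraction there for $N_1$. So the iterates $b^{(k)}$ are $N_1$-Cauchy.

Put $M_s=\sup_kN_s(b^{(k)})$. The hypotheses give
$$N_{s+1}(b^{(k+1)})\le\tfrac12N_{s+1}(b^{(k)})+\varepsilon_s(1+M_s)+C_sM_s^2 .$$
Hence $M_{s+1}\le2\varepsilon_s(1+M_s)+2C_sM_s^2$. By induction, each $M_s$ is finite and tends to $0$ as $\nu\to\infty$. The Cauchy–Schwarz inequality $N_s^2\le N_0N_{2s}$ now shows that the iterates are Cauchy in every norm. ∎

The threshold for $\nu$, the bounds and the rates of convergence depend only on $C$, $C_s$ and $\varepsilon_s$.

**Theorem 4.2.** *For all large $\nu$ there is a connection $\nabla^\nu$ on $E$ with*
$$[\nabla^\nu_j,\nabla^\nu_k]=\frac{\Phi_{jk}}{2\pi i},$$
*whose induced derivations are $D^\nu_j=\partial_j+r_j^\nu$, with $r^\nu_j\in\mathcal I$ and $r_j^\nu\to0$ as $\nu\to\infty$.*

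*Proof. Step 1: choice of norms.* Apply Lemma 2.1 to $r_j$ to get $h_j^\nu$. The connection $\nabla-h^\nu$ induces $\partial_j+q_j^\nu$, where $q_j^\nu=r_j-\operatorname{ad}h_j^\nu\to0$. Let $F^\nu$ be its curvature. By (5),
$$\operatorname{ad}F_{jk}^\nu=[\partial_j+q^\nu_j,\ \partial_k+q^\nu_k]\longrightarrow0 .$$
Choose
$$\eta_\nu=\nu^{-1}\big(1+\max_{j,k}\|F^\nu_{jk}\|_\nu\big)^{-1}.$$
Then $N_s(F_{jk}^\nu)\to0$ for every $s$.

*Step 2: solving in Coulomb gauge.* Define commuting Fourier multipliers $K_j$ by
$$K_j1=0,\qquad K_jV_z=\frac{(Pz)_j}{Pz\cdot Pz}\,V_z\quad(z\ne0).$$
Then $\sum_jK_j\partial_jb=b-\tau'(b)$. Since $P$ is real and invertible, there is a constant $C_P$, depending only on $P$, with
$$N_{s+1}(K_jb)\le C_PN_s(b),\qquad\|K_jb\|_{s+1}\le C_P\|b\|_s.\tag{7}$$
Consider the following equation for $b\in\mathcal B^n$:
$$b_k=-\sum_jK_jG_{jk},\qquad G_{jk}=F^\nu_{jk}+q^\nu_jb_k-q^\nu_kb_j+[b_j,b_k].\tag{8}$$
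By (3), (4) and (7), it satisfies the hypotheses of Lemma 4.1. Let $b=b^\nu$ be the resulting solution, and put
$$\nabla^\nu=\nabla-h^\nu+b^\nu,\qquad r^\nu_j=q_j^\nu+\operatorname{ad}b_j^\nu.$$
Since $\|\operatorname{ad}b_j^\nu\|_s\le N_s(b^\nu)$, we have $r_j^\nu\to0$. The element $b^\nu$ itself need not be small in $\mathcal B$.

*Step 3: the curvature is scalar.* By (6), the curvature of $\nabla^\nu$ is
$$\tilde F_{jk}=\partial_jb_k-\partial_kb_j+G_{jk}.$$
Equation (8) gives $\tau'(b_k)=0$. Since $G$ is antisymmetric, it also gives $\sum_kK_kb_k=0$. Hence
$$\sum_jK_j\tilde F_{jk}=b_k-0-b_k=0.\tag{9}$$
Put $F^\circ_{jk}=\tilde F_{jk}-\tau'(\tilde F_{jk})$. Apply $K_i$ to the Bianchi identity in (5) for $\nabla^\nu$, and sum over $i$. Using (9), and the fact that derivations kill scalars, we obtain
$$F^\circ_{jk}=-\sum_iK_i\big(r_i^\nu F^\circ_{jk}+r^\nu_jF^\circ_{ki}+r^\nu_kF^\circ_{ij}\big).$$
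By (2) and (7),
$$\max_{j,k}\|F^\circ_{jk}\|_1\le3nC_P\,\max_i\|r_i^\nu\|_0\,\max_{j,k}\|F^\circ_{jk}\|_1 .$$
So $F^\circ=0$ for large $\nu$. Then $\tilde F_{jk}=\tau'(\tilde F_{jk})=\Phi_{jk}/2\pi i$. ∎

By (5), the derivations $D_1^\nu,\dots,D_n^\nu$ commute. We next find their joint eigenvectors. For $\lambda\in\mathbb C^n$ put
$$\mathcal B^\nu_\lambda=\{w\in\mathcal B:D_j^\nu w=\lambda_jw\text{ for all }j\}.$$

**Lemma 4.3.** *Fix $\lambda\in\mathbb C^n$. The following hold for all sufficiently large $\nu$.*

1. *If $\lambda\notin P\mathbb Z^n$, then $\mathcal B_\lambda^\nu=0$.*
2. *If $\lambda=Py$ with $y\in\mathbb Z^n$, then $\mathcal B^\nu_\lambda=\mathbb CW_y^\nu$, where $W^\nu_y\to V_y$ in $\mathcal B$. In particular $\mathcal B_0^\nu=\mathbb C$.*

*Proof.* There is $c>0$ such that $|Pz-\lambda|\ge c\langle z\rangle$ for all $z\in\mathbb Z^n$ with $Pz\ne\lambda$. Let $w\in\mathcal B_\lambda^\nu$, and in case (2) assume that its coefficient $w_y$ is zero. Then
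$$c\|w\|_1\le\sum_j\|(\partial_j-\lambda_j)w\|_0\le\sum_j\|r_j^\nu\|_0\,\|w\|_1 .$$
So $w=0$ for large $\nu$. This proves (1), and shows that the dimension in (2) is at most one.

For existence, put $\partial_j^y=\partial_j-(Py)_j$, and let $\pi_y$ be the projection onto the Fourier mode $y$. Define $K_j^y$ like $K_j$, with $P(z-y)$ in place of $Pz$ and with $K_j^yV_y=0$. Then $\sum_jK_j^y\partial_j^y=1-\pi_y$, and (7) holds with a constant depending also on $y$. Lemma 4.1, with $\eta=1$, $Q=0$ and unknown $w-V_y$, gives solutions $w=W_y^\nu\to V_y$ of
$$w=V_y-\sum_jK^y_jr^\nu_jw .$$

Put $\zeta_j=(\partial_j^y+r_j^\nu)w$ and $\|\zeta\|_1=\max_j\|\zeta_j\|_1$. We must show that $\zeta=0$.

The equation for $w$ gives $\sum_jK_j^y\zeta_j=0$. Commutativity of the $D_j^\nu$ gives
$$(\partial_j^y+r_j^\nu)\zeta_k=(\partial^y_k+r_k^\nu)\zeta_j.$$
Apply $K_j^y$ and sum over $j$ to get
$$(1-\pi_y)\zeta_k=\sum_jK_j^y(r^\nu_k\zeta_j-r^\nu_j\zeta_k).$$
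Thus $\|(1-\pi_y)\zeta_k\|_1\le o(1)\|\zeta\|_1$.

For large $\nu$ we can write $w=e^hV_y$ with $h\in\mathcal B$. Then
$$\tau'\big(D_k^\nu(w)w^{-1}\big)=\tau'(D_k^\nu h)+\tau'\big(D^\nu_k(V_y)V_y^{-1}\big)=(Py)_k .$$
This says that $\tau'(\zeta_kw^{-1})=0$. The $y$-th coefficient of $\zeta_k$ therefore equals $\tau'(\zeta_k(V_y^{-1}-w^{-1}))$, whose modulus is at most $o(1)\|\zeta\|_1$.

Together these estimates give $\|\zeta\|_1\le o(1)\|\zeta\|_1$. So $\zeta=0$ for large $\nu$. ∎

## 5. Proof of Theorem A

### Parallel transport

Any connection $p\delta_j+b_j$ is the restriction to $E$ of the operators $\delta_j+\beta_j$ on $\mathcal A^N$, where $\beta_j=(2p-1)\delta_j(p)+b_j$. These operators commute with $p$. For $t\in\mathbb R^n$, solve
$$c'(s)=2\pi i\,c(s)\,\alpha_{st}(t\cdot\beta),\qquad c(0)=1$$
in $M_N(\mathcal A)$. The Dyson series converges in each of our submultiplicative norms. The operators $\xi\mapsto c(s)\alpha_{st}(\xi)$ form a smooth one-parameter group with generator $2\pi i\,t\cdot(\delta+\beta)$, and they preserve $E$.

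Apply this to $\nabla^\nu$, and let $S_t:E\to E$ be the operator at $s=1$. Then
$$S_t(\xi a)=S_t(\xi)\,\alpha_t(a),\qquad[\nabla^\nu_k,S_t]=(\Phi t)_kS_t,\tag{10}$$
$$S_twS_t^{-1}=e(t\cdot\lambda)\,w\qquad(w\in\mathcal B_\lambda^\nu).\tag{11}$$
The first identity is clear. For the other two, differentiate $S_{st}\nabla_k^\nu S_{-st}$ and $S_{st}wS_{-st}$ in $s$. The derivatives are $-(\Phi t)_k$ and $2\pi i(t\cdot\lambda)S_{st}wS_{-st}$, respectively.

### The integral matrix

For $(m,x)\in\mathbb R^n\oplus\mathbb R^n$ define
$$t=m-\theta x,\qquad y=P^{-1}(x+\Phi t),\qquad m'=P^{\mathsf T}t+\theta'y,\qquad g(m,x)=(m',y).\tag{12}$$
These are Schwarz's formulas [S] for a complete Morita equivalence. The linear map $g$ does not depend on $\nu$.

**Proposition 5.1.** *We have $g\in SO(n,n|\mathbb Z)$ and $\theta'=g\theta$. Moreover*
$$g_{21}\theta+g_{22}=P^{-1},\qquad g_{21}=P^{-1}\Phi .$$

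*Proof.* Fix $(m,x)\in\mathbb Z^{2n}$, and define $T\xi=S_t(\xi U_x)$. We have $U_x^{-1}aU_x=\alpha_{\theta x}(a)$ and $\alpha_{t+\theta x}=\alpha_m=\mathrm{id}$. So $T$ is $\mathcal A$-linear, and hence is an invertible element of $\mathcal B$. By (10),
$$T\in\mathcal B^\nu_{x+\Phi t}.$$
This holds for all large $\nu$, and the eigenvalue is independent of $\nu$. Lemma 4.3 therefore shows that $y\in\mathbb Z^n$, and that $T$ is a multiple of $W_y^\nu$ for large $\nu$. Taking $x=0$ shows in particular that $\Phi$ is real.

Fix $z\in\mathbb Z^n$. Right multiplication by $U_x$ commutes with $\mathcal B$, so (11) gives
$$W^\nu_yW^\nu_z=e(t\cdot Pz)\,W_z^\nu W_y^\nu .$$
Letting $\nu\to\infty$, we get $e(y\cdot\theta'z)=e(t\cdot Pz)$. Since $z$ is arbitrary, $m'=P^{\mathsf T}t+\theta'y\in\mathbb Z^n$. So $g$ is an integer matrix.

Since $\theta$, $\theta'$ and $\Phi$ are skew-symmetric,
$$m'\cdot y=t\cdot Py=t\cdot x=m\cdot x .$$
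By (12), $g$ is a product of three unipotent matrices and $\operatorname{diag}(P^{\mathsf T},P^{-1})$. So $\det g=1$.

Finally, $g(\theta x,x)=(\theta'P^{-1}x,P^{-1}x)$. This gives $g_{21}\theta+g_{22}=P^{-1}$ and $g\theta=\theta'$. The formula for $g_{21}$ is read off from (12). ∎

This proves Theorem A(1).

Suppose that $\Phi=0$. Then (12) gives
$$g_{11}=P^{\mathsf T},\qquad g_{22}=P^{-1},\qquad g_{12}=\theta'P^{-1}-P^{\mathsf T}\theta.$$
Hence
$$P\in GL_n(\mathbb Z),\qquad\theta'-P^{\mathsf T}\theta P=g_{12}P\in M_n(\mathbb Z).\tag{13}$$
An isomorphism $\phi:\mathcal B\to\mathcal A$ gives the bimodule $E=\mathcal A$, with $p=1$. The connection $\delta$ is flat, so $\Phi=0$, and (13) proves Theorem A(2). ∎

## 6. Proof of Theorem B

**Lemma 6.1.** *Suppose that $\Phi=0$. For large $\nu$, the right module $E$ is free on one element $\xi$ satisfying $\nabla_j^\nu\xi=\lambda_j\xi$ for some $\lambda\in\mathbb C^n$. Moreover, there are nonzero scalars $c_l^\nu$ with*
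$$W^\nu_{e_l}\,\xi=c^\nu_l\,\xi\,U_{Pe_l}\qquad(1\le l\le n).$$

*Proof.* The $\nabla_j^\nu$ commute, so $t\mapsto S_t$ is a continuous representation of $\mathbb R^n$. By (10), $S_{e_j}\in\mathcal B_0^\nu=\mathbb C$. Write $S_{e_j}=e(\lambda_j)$. Then $\tilde S_t=e(-t\cdot\lambda)S_t$ is a representation of $\mathbb T^n$ on $E$, so it has a nonzero weight vector. Right multiplication by $U_x$ shifts weights by $x$. Hence there is a nonzero fixed vector $\xi$, and $\nabla_j^\nu\xi=\lambda_j\xi$.

Define $\ell:E\to\mathcal A$ by
$$\ell(\zeta)=\frac1{\tau(\xi^\dagger\xi)}\int_{\mathbb T^n}\alpha_t\big(\xi^\dagger\,\tilde S_{-t}\zeta\big)\,dt .$$
This map is $\mathcal A$-linear and equivariant, and $\ell(\xi)=1$. The endomorphism $\zeta\mapsto\xi\,\ell(\zeta)$ commutes with all $\tilde S_t$, so it lies in $\mathcal B_0^\nu=\mathbb C$. It fixes $\xi$, so it is the identity. Thus $\xi$ is a basis of $E$.

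Write $W^\nu_{e_l}\xi=\xi a$. Applying $\nabla_j^\nu$ gives $\delta_ja=(Pe_l)_j\,a$. So $a$ is a multiple of $U_{Pe_l}$, and it is nonzero because $W_{e_l}^\nu$ is invertible. ∎

Now take $E=\mathcal A$, with left action through $\phi\psi$, where $\psi$ is the shear of Proposition 3.1. The basis $\xi$ is then an invertible element $u_\nu\in\mathcal A$, and
$$\phi\psi(W_{e_l}^\nu)=c_l^\nu\,u_\nu U_{Pe_l}u_\nu^{-1}.\tag{14}$$
So the spectrum of $W_{e_l}^\nu$ lies on the circle of radius $|c_l^\nu|$. Since $W^\nu_{e_l}\to V_l$, we get $|c_l^\nu|\to1$.

Choose a sequence $\nu\to\infty$ along which $c_l^\nu\to c_l$ for each $l$. By (13), $\mu(V_l)=c_lU_{Pe_l}$ defines a monomial isomorphism. By (14), $u_\nu\mu(V_l)u_\nu^{-1}\to\phi\psi(V_l)$.

Suppose that $\phi$ preserves the involution. Then each of the maps $D_j,r_j,q_j^\nu,K_j$ exchanges self-adjoint and skew-adjoint elements. Also $h^\nu$ is self-adjoint and $F^\nu$ is skew-adjoint. So the iterates for (8) are self-adjoint, and hence so is $b^\nu$.

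The equation $\nabla_j^\nu u_\nu=\lambda_ju_\nu$ now gives
$$\delta_j(u_\nu^*u_\nu)=(\lambda_j-\bar\lambda_j)\,u_\nu^*u_\nu .$$
Applying $\tau$ shows that $\lambda$ is real. Then $u_\nu^*u_\nu$ is a scalar, and we may take $u_\nu$ unitary.

Finally, let $\phi_k$ be any family of \*-isomorphisms that is bounded on the generators. Up to a phase, $\phi_k(V_y)$ is a product of $|y|$ unitaries from a bounded set. The Leibniz rule gives
$$\|\delta^\gamma\phi_k(V_y)\|\le C_\gamma\langle y\rangle^{|\gamma|},\tag{15}$$
uniformly in $k$. So the family is equicontinuous, and convergence on the generators implies convergence everywhere. This proves Theorem B. ∎

## 7. Proof of Theorem C

Now $\theta'=\theta$ is nondegenerate, and no shears are needed.

### Part (1)

An invertible bimodule $E$ induces a map on derivations modulo inner derivations. It sends $\delta$ to $D$ when some linear $T:E\to E$ satisfies
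$$T(b\xi a)=D(b)\xi a+b(T\xi)a+b\xi\,\delta(a).$$
This is the map in Step 1 of Proposition 3.1. It depends only on the class of $E$, and it is compatible with tensor products. The matrix $P=P_E$ describes it modulo $\mathcal I$. Hence $P_{E'\otimes E}=P_EP_{E'}$.

Put $J(g)=g_{21}\theta+g_{22}$. On the stabilizer of $\theta$, the map $J$ is a homomorphism. It is injective: if $J(g)=I$, then $g_{21}\theta$ and $(g_{11}-I)\theta$ are integral, and nondegeneracy forces $g=I$. Proposition 5.1 gives an element $g_E$ of the stabilizer with $J(g_E)=P_E^{-1}$. So $E\mapsto g_E$ is a well-defined homomorphism.

It is onto because the bimodule constructed for $g$ in [Li, §4] has $P=(g_{21}\theta+g_{22})^{-1}$. In detail, that bimodule is composed of a Heisenberg bimodule and monomial isomorphisms. For the Heisenberg bimodule, $P$ is the matrix $\mathscr A$ in the proof of [Li, Proposition 4.1], where it is shown that $\mathscr A^{-1}=C'\theta+D'$. For monomial isomorphisms the identity is immediate, and it is preserved under composition.

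If $g_E=I$, then $P=I$ and $\Phi=0$. By Lemma 6.1, $E$ comes from an automorphism $\phi$. By §6, $\phi$ is a limit on the generators of maps $\operatorname{Ad}u_k\circ\alpha_t$. Nondegeneracy makes $\theta\mathbb Z^n$ dense in $\mathbb T^n$, and $\operatorname{Ad}U_x=\alpha_{-\theta x}$. So $\phi$ is a limit on the generators of inner automorphisms.

Conversely, every automorphism $\phi$ preserves $\tau$, which is the only normalized continuous trace. So Lemma 2.1 gives
$$(P_\phi)_{jl}=\tau\big(\delta_j(\phi(U_l))\,\phi(U_l)^{-1}\big).\tag{16}$$
The map $w\mapsto\tau(\delta_j(w)w^{-1})$ is continuous and conjugation invariant on $\mathcal A^\times$. Hence limits of inner automorphisms have $P=I$. ∎

### Part (2)

The map $\phi\mapsto P_\phi$ is a homomorphism $\operatorname{Diff}(\mathcal A)\to GL_n(\mathbb Z)_\theta$, by (13). It is continuous by (16), and the monomial automorphisms show that it is onto. The argument of part (1), with unitary $u_k$ and (15), identifies its kernel with $G_\theta$. ∎

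### Part (3)

By (15), the topology of $\operatorname{Diff}(\mathcal A)$ is a metrizable group topology, and it can be tested on the generators.

The map $H_\theta\to G_\theta$ is continuous. It is also injective. Indeed, if $\operatorname{Ad}u\circ\alpha_t=\mathrm{id}$, then $u$ is a joint eigenvector of all $\operatorname{Ad}U_y$. By nondegeneracy $u\in\mathbb TU_x$ for some $x$, and then $t=\theta x$ in $\mathbb T^n$.

Let $Y$ be a closed disc of any dimension $\ge0$. Let $(\phi_\omega)_{\omega\in Y}$ be a continuous family in $G_\theta$ whose restriction to $\partial Y$ is a continuous family in $H_\theta$. It suffices to construct a continuous family $\phi_\omega^\nu\in G_\theta$ on $Y\times[\nu_0,\infty]$, with $\phi_\omega^\infty=\phi_\omega$, whose restriction to
$$Y'=(Y\times\{\nu_0\})\cup(\partial Y\times[\nu_0,\infty])$$
is continuous into $H_\theta$.

*The construction in families.* The derivations $r_j=\phi_\omega^{-1}\delta_j\phi_\omega-\delta_j$ depend continuously on $\omega$. Run §§4–6, including a maximum over $\omega\in Y$ in the definition of $\eta_\nu$. Since $P=I$ is already known, Lemma 4.3 is needed only for $\lambda=0,e_1,\dots,e_n$. All estimates are uniform in $\omega$, so one threshold $\nu_0$ works for all of $Y$.

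The iterates defining $b^\nu$ and $W^\nu_{e_l}$ are continuous in $(\omega,\nu)$. They converge locally uniformly, since $\eta_\nu$ is locally bounded below. Thus $b^\nu$ is continuous on $Y\times[\nu_0,\infty)$. The families $r^\nu$ and $W_{e_l}^\nu$ are continuous on $Y\times[\nu_0,\infty]$, with $r^\infty=0$ and $W_{e_l}^\infty=U_l$.

For finite $\nu$, (14) shows that
$$\phi_\omega^\nu(U_l)=\phi_\omega(W_{e_l}^\nu)/\|W_{e_l}^\nu\|$$
defines an automorphism of the form $\operatorname{Ad}u_\nu\circ\alpha_t$.

*Continuity into $G_\theta$.* The \*-automorphism $\rho=\phi_\omega^{-1}\phi_\omega^\nu$ depends continuously on $(\omega,\nu)\in Y\times[\nu_0,\infty]$ on each generator. It satisfies $D_j^\nu\rho=\rho\,\delta_j$. For fixed $a$, the Fourier coefficients of $\rho^{-1}(a)$ are $\tau(a\,\rho(U_y)^*)$, and these are continuous. Also
$$\|\delta^\gamma\rho^{-1}(a)\|=\|(D^\nu)^\gamma a\|$$
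is uniformly bounded for each $\gamma$. So $\rho^{-1}(a)$ is continuous as well.

*Continuity into $H_\theta$ on $Y'$.* For $\omega\in\partial Y$ write $\phi_\omega=\operatorname{Ad}u\circ\alpha_t$. Then $r_j=\operatorname{ad}h_j$, where $h_j$ is the trace-zero part of $\alpha_{-t}(u^*\delta_ju)$. This element depends continuously on $\omega\in\partial Y$. The connection $\nabla^\infty=\nabla-h$ has the unitary $u$ as a joint eigenvector, so it is flat.

It follows that $h^\nu\to h$ and $F^\nu\to0$ in $\mathcal B$, uniformly on $\partial Y$. The iterates for (8) do not depend on $\eta$. Applying Lemma 4.1 with $\eta=1$ therefore shows that $b^\nu\to0$ in $\mathcal B$, uniformly on $\partial Y$. Hence the coefficients of the connections $\nabla^\nu$ form a bounded set as $(\omega,\nu)$ ranges over $Y'$.

At each point of $Y'$ we have $\phi_\omega^\nu=\operatorname{Ad}u\circ\alpha_t$, with $u$ unitary, $\nabla_j^\nu u=\lambda_ju$ and $\lambda$ real. Replacing $u$ by $uU_x$ and adjusting $t$, we may assume that $\lambda\in[0,1]^n$. The eigenvalue equation then bounds all derivatives of $u$, uniformly on $Y'$.

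Along any convergent sequence in $Y'$, a subsequence of the pairs $(u,t)$ therefore converges in $\mathcal U\times\mathbb T^n$. Its limit represents the correct element of $H_\theta$, by continuity into $G_\theta$ and injectivity of $H_\theta\to G_\theta$. So the family is continuous into $H_\theta$ on $Y'$. This proves Theorem C. ∎

**Corollary 7.1.** *For nondegenerate $\theta$ there is an exact sequence*
$$1\to K_1(\mathcal A_\theta)/\langle[U_1],\dots,[U_n]\rangle\to\pi_0\operatorname{Diff}(\mathcal A_\theta)\to GL_n(\mathbb Z)_\theta\to1,$$
*where $K_1$ denotes topological K-theory. In particular, every smooth irrational rotation algebra has mapping class group $SL_2(\mathbb Z)$.*

*Proof.* By Theorem C(3), $\pi_0G_\theta=\pi_0H_\theta=\pi_0\mathcal U/\langle[U_l]\rangle$. Rieffel [R2, §8] proved that, when $\theta$ is not rational, the group of components of the unitary group of the C\*-completion maps isomorphically onto $K_1$. By (F1), the same holds for $\mathcal U$. Now apply Theorem C(2). For $n=2$, the classes $[U_1],[U_2]$ generate $K_1$, and $GL_2(\mathbb Z)_\theta=SL_2(\mathbb Z)$. ∎
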